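\documentclass[12pt]{article}
\usepackage{times}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cf}{\mathbf{c}}

\title{Sharp asymptotics in the semiclassical Ohsawa--Takegoshi\\ theorem for singular subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

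\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We determine the cost of extending holomorphic sections and jets of high powers of a positive line bundle from an arbitrary analytic subset of a compact complex manifold.

For the $p$-th power, the norm of the $L^2$-optimal extension operator, in the semiclassical normalization, is asymptotic to $c_0p^{\gamma}$. Here $\gamma\geq 0$ is a rational number attached to the singularities. The same operator has the optimal order of growth $p^\gamma$ for every $L^q$-norm. For the sup-norm, this replaces the subexponential bounds of Zhang and Bost by the exact order.

As an application, we show that extension from a hypersurface is possible without loss if and only if the hypersurface is Lipschitz normally embedded. For sections, we also give a formula for the exponent of any hypersurface.

\tableofcontents

\section{Introduction}

The purpose of this paper is to find how large the optimal holomorphic extension of a section, or of a jet, of a high power of a positive line bundle must be when it is extended from a singular subvariety.

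Let $X$ be a connected compact complex manifold of dimension $n$. Let $(L,h^L)$ be a positive line bundle over $X$, with Kähler form $\omega=\frac{\sqrt{-1}}{2\pi}R^L$. Let $Y\subsetneq X$ be a non-empty closed analytic subset. \emph{We make no assumption on the singularities of $Y$ or on the dimensions of its components.}

Fix $k\in\N$, and let $\II\subset\OO_X$ be the coherent ideal of functions whose derivatives of order $\le k$ vanish on $Y$. A \emph{holomorphic $k$-jet along $Y$} is an element $g\in H^0(X,L^p\otimes\OO_X/\II)$. For $k=0$, this is a holomorphic section of $L^p$ over $Y$. Its pointwise norm on $Y$ is defined by
\begin{equation}\label{eq_jet}
|g|_p^2:=\sum_{l=0}^k\frac{|\nabla^lf|^2}{l!\,(2\pi p)^l},
\end{equation}
where $f$ is a local holomorphic lift of $g$ and $\nabla$ is the $(1,0)$-part of the Chern connection.

We measure volumes with $p\omega$. Thus $dv_{X,p}:=(p\omega)^n/n!$, and $dv_{Y,p}$ equals $(p\omega)^m/m!$ on each $m$-dimensional irreducible component of $Y$. The norms $\|f\|_{L^q(X)}$ and $\|g\|_{L^q(Y)}$ are the $L^q$-norms of $|f|$ and $|g|_p$ for these measures.

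By Serre's vanishing theorem, for large $p$ every jet $g$ extends to a section $f\in H^0(X,L^p)$. Let $\E_pg$ be the extension of minimal $L^2$-norm, and let $\|\E_p\|$ be the $L^2$-operator norm of $\E_p$. For $q\in[1,\infty]$, let $\Lambda_{p,q}$ be the least constant such that every $g$ has an extension with
\begin{equation}
\|f\|_{L^q(X)}\le\Lambda_{p,q}\|g\|_{L^q(Y)}.
\end{equation}
In particular, $\Lambda_{p,2}=\|\E_p\|$.

When $Y$ is a submanifold, Finski obtained complete asymptotics of the optimal extensions, for sections in \cite{Fin1} and for jets in \cite{Fin2}. For $k=0$, his results give $\|\E_p\|\to1$ and $\Lambda_{p,\infty}\le1+C/\sqrt p$. For singular $Y$, the best general bounds we know of in the literature are of the form $e^{\epsilon p}$, for every $\epsilon>0$. They were proved for use in Arakelov geometry by Zhang \cite{Zhang}, Bost \cite{Bost} and Randriambololona \cite{Ran}. The Ohsawa--Takegoshi theorem \cite{OT}, \cite{DemExt} does not apply directly. It involves a measure on $Y$ whose density blows up at the singularities, and it is false without this density, see Diederich--Mazzilli \cite{DM} and Guan--Li \cite{GL}. Our first result settles the general case.

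\begin{thm}\label{thm_main}
There are a rational number $\gamma=\gamma_k\ge0$ and a constant $c_0>0$ such that, as $p\to\infty$,
\begin{equation}
\|\E_p\|\sim c_0\,p^{\gamma}.
\end{equation}
\end{thm}

\begin{rem}
a) If $Y$ has pure dimension $m$ and volumes are measured with $\omega$, as in \cite{Fin1}, \cite{Fin2}, the asymptotics becomes $c_0p^{\gamma-\frac{n-m}{2}}$.

b) The constant $c_0$ is obtained by a limiting argument. We give neither a closed formula for it nor lower order terms.
\end{rem}

The operator $\E_p$ is local at the scale $1/\sqrt p$, and it is optimal up to a constant for all $L^q$-norms simultaneously.

\begin{thm}\label{thm_lq}
There are $c,C>0$ such that for all large $p$, all jets $g$ and all $x\in X$,
\begin{equation}\label{eq_pointwise}
|\E_pg(x)|\le Cp^{\gamma}\int_Ye^{-c\sqrt p\,\dist(x,y)}\,|g|_p(y)\,dv_{Y,p}(y).
\end{equation}
Moreover, for all $q\in[1,\infty]$,
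\begin{equation}\label{eq_lq}
C^{-1}p^\gamma\le\Lambda_{p,q}\le\|\E_p\|_{L^q(Y)\to L^q(X)}\le Cp^\gamma .
\end{equation}
\end{thm}

We now describe the exponent. For a holomorphic function $f$, put $[f]_t:=\sum_{l\le k}t^l|\nabla^lf|$. For $R\ge1$ and small $t>0$, let $\lambda_R(t)$ be the infimum of the numbers $\lambda$ with the following property: for every $x\in X$ and every holomorphic function $f$ on the ball $B(x,Rt)$, there is a holomorphic function $f'$ on $B(x,t)$ with
\begin{equation}\label{eq_lambda}
f'\equiv f \mod \II,\qquad \sup_{B(x,t)}|f'|\le\lambda\sup_{Y\cap B(x,Rt)}[f]_t .
\end{equation}

\begin{thm}\label{thm_local}
The number $\gamma$ is the least $s\in\R$ such that, for some $R$, one has $\lambda_R(t)=O(t^{-2s})$ as $t\to0$. In particular, $\gamma$ does not depend on $(L,h^L)$. It is determined by $k$ and by the germs of the pair $(X,Y)$ at the points of $Y$.
\end{thm}

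To say when there is no loss, take $x_j\to x_\infty$ in $X$ and $t_j\to0$. In a chart around $x_\infty$, let $\II_j$ be the pull-back of $\II$ by $\zeta\mapsto x_j+t_j\zeta$. We say that $\II_j$ \emph{converges} to an ideal $\II_\infty\subset\OO_{\C^n}$ if the following two conditions hold.
\begin{itemize}
\item[(i)] Every germ of $\II_\infty$ is, near its base point, a uniform limit of sections of the $\II_j$.
\item[(ii)] Every locally uniform limit of sections of a subsequence of the $\II_j$ is a section of $\II_\infty$.
\end{itemize}
We call $\II_\infty$ a \emph{rescaled limit}. A change of chart transforms it by a linear map. Recall also that $Y$ is \emph{Lipschitz normally embedded} if there is $C$ such that any two sufficiently close points $y,y'\in Y$ are joined by a path in $Y$ of length at most $C\dist(y,y')$.

\begin{thm}\label{thm_crit}
a) One has $\gamma_k=0$ if and only if every rescaled limit $\II_\infty$ consists of all germs whose derivatives of order $\le k$ vanish on the zero set of $\II_\infty$. For $k=0$, this means that all rescaled limits are radical.

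b) If $\gamma_0=0$, then $Y$ is Lipschitz normally embedded.

c) If $Y$ is a hypersurface and $k$ is arbitrary, then $\gamma_k=0$ if and only if $Y$ is Lipschitz normally embedded.

d) If $k=0$ and $\liminf_{p}\Lambda_{p,\infty}=1$, then $Y$ is smooth.
\end{thm}

\begin{rem}
a) For Bargmann--Fock spaces, Pingali--Varolin \cite{PV} proved extension without loss from singular hypersurfaces under a uniform transversality assumption. Lipschitz normal embeddings were related to reduced tangent cones by Fernandes--Sampaio \cite{FS}.

b) The converse of b) fails in higher codimension. Let $Y\subset\mathbb P^3$ be the closure of the union of the curves $(s,0,0)$, $(0,s,0)$, $(s,s,0)$, $(s,-s,s^2)$. They are smooth and have distinct tangents at $0$, so $Y$ is Lipschitz normally embedded. Every function vanishing on $Y$ has zero differential at $0$, while $z_3=O(t^2)$ on $Y\cap B(0,t)$. By Cauchy's inequality and Theorem \ref{thm_local}, $\gamma_0\ge\frac12$.
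\end{rem}

For hypersurfaces, the exponent $\gamma_0$ can be read off from the equation. Let $B_Y(y,t)$ be the set of points joined to $y$ by a path in $Y$ of length $<t$.

\begin{thm}\label{thm_hyp}
Let $Y$ be a hypersurface, and let $\phi$ be the canonical section of $\OO_X(Y)$. Then $\gamma_0$ is the least $s$ for which there is $C$ such that, for all $y\in Y$ and all small $t$,
\begin{equation}\label{eq_hyp}
\sup_{B(y,t)}|\phi|\le C\,t^{1-2s}\sup_{B_Y(y,t)}|d\phi| .
\end{equation}
Suppose that $n=2$ and that $Y$ is singular. At each singular point choose coordinates $(z,w)$ whose $w$-axis is not tangent to $Y$, and let $w=\tau_i(z)$ be the Puiseux roots of $\phi$. Then
\begin{equation}\label{eq_curve}
\gamma_0=\frac12\max\sum_{l\ne i}\big(\operatorname{ord}_z(\tau_i-\tau_l)-1\big),
\end{equation}
where the maximum is over all singular points and all $i$.
\end{thm}

For instance, the singularity $w^a=z^b$, $2\le a\le b$, contributes $\frac{(a-1)(b-a)}{2a}$. A node causes no loss, a cusp costs $p^{1/4}$, and a tacnode costs $p^{1/2}$.

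Let us comment on the proofs and their sources. We first need division estimates which are uniform over polynomial modules of bounded degree. They rest on privileged neighborhoods, as in Douady \cite{Dou} and Grauert \cite{Gra}. We globalize them by cohomology with bounds, as in H\"ormander \cite[\S7.6]{Hor}, and deduce that the projector onto $H^0(X,L^p\otimes\II)$ is local. On projective space, approximate locality of this projector is the substance of the Arveson--Douglas conjecture. That conjecture was recently proved by Bruce--Dor-On \cite{BD} and by Ding--Fang--Tang \cite{DFT1}, \cite{DFT2}; the latter authors use Hilbert schemes and division estimates. Proposition \ref{prop_div}, Theorem \ref{thm_lift} and Proposition \ref{prop_proj} belong to the same circle of ideas, and we claim no priority for them. We prove them in the form we need, which allows arbitrarily degenerate norms.

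Those statements involve only norms induced from $X$, and say nothing about the size of a section on $Y$. The main new ingredient is Theorem \ref{thm_two}. It shows that a function which is small along $Y$ is locally a bounded combination of algebraic sections of fixed degree which are equally small along all of $Y$. Its proof applies the Ohsawa--Takegoshi theorem to a diagonal, in the spirit of Siu's effective global generation \cite{Siu}, and then uses the determinant trick from the theory of integral dependence. As a result, almost extremal jets can be found in finite-dimensional subanalytic families. O-minimality then gives the rational exponent and the limit $c_0$. For hypersurfaces we use Lagrange interpolation; compare the divided differences of Alexandre--Mazzilli \cite{AM}.

The paper has the following structure. Section \ref{sect_div} contains the local division theorems. In Section \ref{sect_glob} we globalize them and compare $\Lambda_{p,q}$ with $\lambda_R$. Theorems \ref{thm_main}, \ref{thm_lq} and \ref{thm_local} are proved in Section \ref{sect_as}, and Theorems \ref{thm_crit} and \ref{thm_hyp} in Section \ref{sect_geom}.

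\medskip\noindent\textbf{Notations.}
We fix an embedding $X\subset\mathbb P^N$ and put $A:=\OO(1)|_X$, with the Fubini--Study metric. By \cite{GAGA}, $Y$ and all coherent sheaves on $X$ are algebraic. From now on, the balls $B(x,r)\subset X$ refer to the chordal distance $d$ of $\mathbb P^N$; they are Stein for $r<1$. The expression $[f]_t$ is also used for sections of a fixed power of $A$, and is computed with Fubini--Study metrics. These conventions change distances and $[f]_t$ by bounded factors, so they do not affect the theorems above. Given $t\in(0,1]$, we put
\[
\varrho_x(x'):=1+d(x,x')/t,\qquad\text{so that}\qquad\varrho_x(x'')\le\varrho_x(x')\varrho_{x'}(x'').
\]
The letters $C,c$ denote positive constants which may change from line to line, and $\BB$ is the Euclidean unit ball. Every finite-dimensional normed space has an \emph{Auerbach basis}: a basis of unit vectors $v_i$ such that $|c_i|\le\|\sum_l c_lv_l\|$ for all scalars $c_l$.

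\section{Division with uniform bounds}\label{sect_div}

In this section we write holomorphic functions on small balls as bounded combinations of algebraic sections of fixed degree. Section \ref{sect_mod} deals with sections of a subsheaf. Section \ref{sect_small} deals with functions which are small along $Y$.

\subsection{Modules generated in bounded degree}\label{sect_mod}

We begin with a form of the theorem on privileged neighborhoods. Fix $\kappa\in(0,\infty)^N$ with rationally independent entries. For $\delta>0$, let $\mathcal B$ be the Banach algebra of power series $f=\sum f_\alpha\zeta^\alpha$ with $\|f\|:=\sum|f_\alpha|\delta^{\kappa\cdot\alpha}<\infty$.

\begin{lem}\label{lem_priv}
Let $G$ be a polynomial $r\times s$ matrix. For every small enough $\delta$ there is $K$ such that each $f\in\mathcal B^r\cap G\,\C\{\zeta\}^s$ equals $Ga$ for some $a\in\mathcal B^s$ with $\|a\|\le K\|f\|$.
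\end{lem}

\begin{proof}
Let $\mathcal M:=G\,\C\{\zeta\}^s$. Let $V_\alpha\subset\C^r$ be the space of coefficients $f_\alpha$ of those $f\in\mathcal M$ which have no term $\zeta^\beta$ with $\kappa\cdot\beta<\kappa\cdot\alpha$. Then $\bigoplus V_\alpha\zeta^\alpha$ is a submodule of $\C[\zeta]^r$. It is therefore generated by the lowest terms $e_i\zeta^{\alpha_i}$ of finitely many $h_i\in\mathcal M$. Let $\mathcal R\subset\mathcal B^r$ be the closed subspace of series with $f_\alpha\perp V_\alpha$ for all $\alpha$. Looking at lowest terms, we see that $\mathcal R\cap\mathcal M=0$.

The map
\[
((a_i),R)\mapsto\sum_i\delta^{-\kappa\cdot\alpha_i}a_i\,e_i\zeta^{\alpha_i}+R\in\mathcal B^r,\qquad a_i\in\mathcal B,\ R\in\mathcal R,
\]
has a right inverse, defined monomial by monomial, whose norm is bounded independently of $\delta$. Replacing $e_i\zeta^{\alpha_i}$ by $h_i$ changes the map by an operator whose norm tends to $0$ with $\delta$. So for small $\delta$ the new map also has a bounded right inverse. If $f\in\mathcal M$, its remainder $R$ vanishes. Finally, $h_i\in G\mathcal B^s$ for small $\delta$.
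\end{proof}

\begin{prop}\label{prop_div}
Given $N,r,d_0$, there are $D\in\N$ and $C,\theta>0$ with the following property. Let $V$ be a normed space of dimension $r$, and let $M\subset\C[\zeta_1,\dots,\zeta_N]\otimes V$ be a submodule generated in degree $\le d_0$. Then every section $f$ of the analytic sheaf $M\OO$ over $\BB$ with $|f|\le1$ can be written on $\theta\BB$ as
\[
f=\sum_{i=1}^Da_iP_i,\qquad P_i\in M,\quad|P_i(\zeta)|\le(1+|\zeta|)^D\text{ on }\C^N,
\]
where the $a_i$ are holomorphic and $|a_i|\le C$.
\end{prop}

\begin{proof}
Using an Auerbach basis, we may assume that $V=\C^r$ with its standard norm. Suppose that the statement with $D=C=\theta^{-1}=j$ fails for some $M_j$ and $f_j$. Let $M_j^l$ be the space of elements of $M_j$ of degree $\le l$. After passing to a diagonal subsequence, for each $l$ the spaces $M_j^l$ converge in a Grassmannian to a space $M^l$.

The sum $\bigoplus_lM^l$ is a graded submodule of a free module of rank $r$ over the polynomial ring $\bigoplus_l\C[\zeta]_{\le l}$. Choose finitely many generators $g_i\in M^{l_i}$, among them a basis of $M^{d_0}$, and choose $g_{i,j}\in M_j^{l_i}$ converging to $g_i$. Let $G$ and $G_j$ be the $r\times s$ matrices with these columns. For large $j$, the columns of $G_j$ contain a basis of $M_j^{d_0}$, so they generate $M_j$.

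For each $l$, the matrix $G$ maps $\bigoplus_i\C[\zeta]_{\le l-l_i}$ onto $M^l$, and $G_j$ maps the same space into $M_j^l$. By semicontinuity, the two maps have equal rank for large $j$. Hence their kernels converge. Let $H$ be a matrix whose columns generate the polynomial relations between the $g_i$. We conclude that there are polynomial matrices $H_j\to H$, of bounded degree, with $G_jH_j=0$.

Since $\C\{\zeta\}$ is flat over $\C[\zeta]$, we have $\ker G=\operatorname{im}H$ over $\C\{\zeta\}$. Apply Lemma \ref{lem_priv} to $G$ and $H$ with the same small $\delta$. Every $a\in\mathcal B^s$ can then be written as $a=a'+Hb$ with $\|a'\|\le K\|Ga\|$ and $\|b\|\le K'\|a\|$. The vectors $a$ and $a-H_jb$ have the same image under $G_j$, and for large $j$,
\[
\|a-H_jb\|\le K\|G_ja\|+\big(K\|G-G_j\|+K'\|H-H_j\|\big)\|a\|\le K\|G_ja\|+\tfrac12\|a\|.
\]
By Cartan's Theorem B, the equation $G_ja=f_j$ has a holomorphic solution on $\BB$, and hence one in $\mathcal B^s$. The last inequality shows that the infimum of the norms of its solutions is at most $2K\|f_j\|$. This is bounded by Cauchy's inequalities. The norm of $\mathcal B$ dominates the sup-norm on a fixed ball, so we get a contradiction for large $j$.
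\end{proof}

We transfer this to $X$ as follows. Given $x\in X$, choose a homogeneous coordinate $Z_0$ of maximal modulus at $x$, and let $z\in\C^N$ be the corresponding affine coordinates. By compactness, there is $c_1>0$ such that for small $t$ the ball $|z-z(x)|<c_1t$ admits a holomorphic map $\varpi$ into $B(x,t)$ which is the identity on $X$ and has uniformly bounded derivatives. Put $\zeta:=(z-z(x))/(c_1t)$. On the affine part of $X$, the definition of the chordal distance gives
\begin{equation}\label{eq_chord}
1+|\zeta|\le C(1+|z|)\varrho_x .
\end{equation}

\begin{cor}\label{cor_div}
Let $V$ be a finite-dimensional vector space and $\Sh\subset V\otimes A^{-b}$ a coherent subsheaf. For every large enough $D$ there are $C,\theta,t_0>0$ such that the following holds for every norm on $V$, every $x\in X$ and every $t\le t_0$. Each section $u$ of $\Sh$ over $B(x,t)$ with $|u|\le1$ can be written on $B(x,\theta t)$ as
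\[
u=\sum_{i=1}^Da_iv_i,\qquad v_i\in H^0(X,\Sh\otimes A^{b+D}),\quad|v_i|\le\varrho_x^D\text{ on }X,
\]
where the $a_i$ are holomorphic sections of $A^{-b-D}$ and $|a_i|\le C$.
\end{cor}

\begin{proof}
Trivialize $A$ by $Z_0$. Let $M$ be the module of $V$-valued polynomials whose restrictions to $X$ are sections of $\Sh$. There are only $N+1$ such modules, and affine substitutions do not change the degrees of their generators. Since $u\circ\varpi$ is a section of $M\OO$, Proposition \ref{prop_div} applies. It gives $P_i\in M$ of degree at most some fixed $D_0$. These lie in a fixed finite-dimensional space, so for large $D$ the sections $v_i:=Z_0^DP_i$ belong to $\Sh\otimes A^{b+D}$ on all of $X$. By (\ref{eq_chord}), $|v_i|\le C\varrho_x^{D_0}$, and we move the constant into $a_i$.
\end{proof}

\subsection{Functions which are small along the subvariety}\label{sect_small}

The next theorem links the norms on $X$ and on $Y$. Its constants do not depend on $\epsilon$.

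\begin{thm}\label{thm_two}
For every large enough $D$ there are $C,\theta,t_0>0$ such that the following holds for all $x\in X$, $t\le t_0$ and $\epsilon>0$. Let $f$ be holomorphic on $B(x,t)$, with $|f|\le1$ there and $[f]_t\le\epsilon$ on $Y\cap B(x,t)$. Then $f=\sum_{i=1}^Da_iv_i$ on $B(x,\theta t)$, where the $a_i$ are holomorphic sections of $A^{-D}$ with $|a_i|\le C$, and the $v_i\in H^0(X,A^D)$ satisfy
\begin{equation}\label{eq_two}
|v_i|\le\varrho_x^D\ \text{ on }X,\qquad[v_i]_t\le\epsilon\,\varrho_x^D\ \text{ on }Y.
\end{equation}
\end{thm}

We use the extension theorem in its original form \cite{OT}. For a form $g$ of top degree, write $|g|^2$ for the measure $|g\wedge\bar g|$. Let $S$ be a Stein manifold, $\psi$ a plurisubharmonic function, and $\sigma$ a holomorphic function with $d\sigma\ne0$ on $S':=\sigma^{-1}(0)$. Let $g$ be a holomorphic form of top degree on $S'$ for which the right-hand side below is finite. Then there is a holomorphic form $G$ of top degree on $S$ such that $G=g\wedge d\sigma$ along $S'$ and, with an absolute constant $C$,
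\begin{equation}\label{eq_ot}
\int_S\frac{|G|^2e^{-\psi}}{(1+|\sigma|^2)^2}\le C\int_{S'}|g|^2e^{-\psi}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_two}]
The idea is to express the inequality $[f]_t\le\epsilon$ as a bound on a solution of a fixed system of linear equations.

We work in the coordinates $\zeta$ introduced before (\ref{eq_chord}), and denote by $Z\subset\C^N$ the affine part of $Y$. Replacing $f$ by $f\circ\varpi$, we have $|f|\le1$ on $\BB$, and $|\partial^\alpha f|\le C\epsilon$ on $Z\cap\BB$ for $|\alpha|\le k$.

\emph{Step 1: a space of forms.}
Let $Z^\circ$ be a smooth, affine, dense Zariski open subset of $Z$. Let $\Omega$ be the Hilbert space of holomorphic forms $\eta$, of top degree on each component of $Z^\circ$, with
\[
\|\eta\|^2:=\int_{Z^\circ}|\eta|^2(1+|\zeta|^2)^{-2N}<\infty .
\]
Square-integrable holomorphic forms extend across analytic sets. Hence $\Omega=H^0(\widetilde Z,K_{\widetilde Z}\otimes\OO(2N))$, where $\widetilde Z$ resolves the singularities of the projective closure of $Z$. So $\Omega$ is a finite-dimensional space of algebraic forms. For a given affine chart, only its norm depends on $(x,t)$. It contains the restrictions of the forms with constant coefficients, so its elements have no common zero on $Z^\circ$.

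\emph{Step 2: bounded functions as eigenvalues.}
We claim that for each bounded holomorphic function $h$ on $Z\cap\BB$ there is a holomorphic map $T_h:\BB\to\operatorname{End}\Omega$ such that
\begin{equation}\label{eq_eig}
\big(T_h(y)\eta\big)(y)=h(y)\eta(y)\quad\text{for }y\in Z^\circ\cap\BB,\ \eta\in\Omega,\qquad\sup_{\frac12\BB}\|T_h\|\le C\sup|h|.
\end{equation}
On the Stein manifold $\BB\times Z^\circ$, with points $(\zeta,y)$, consider the functions $\sigma_i:=\zeta_i-y_i$. Their differentials are independent, and their common zero set is a copy of $Z^\circ\cap\BB$. We extend $h\eta$ from this set by applying (\ref{eq_ot}) $N$ times, each time adding $2\log(1+|\sigma_i|^2)$ to the weight. The result has the form $G(\zeta)\wedge d\zeta_1\wedge\dots\wedge d\zeta_N$, where $G(\zeta)$ is a form on $Z^\circ$ and
\[
G(y)(y)=h(y)\eta(y),\qquad\int_\BB\|G(\zeta)\|^2\le C\sup|h|^2\,\|\eta\|^2 .
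\]
By the mean value inequality, $G$ is a holomorphic map into $\Omega$, bounded by $C\sup|h|\,\|\eta\|$ on $\frac12\BB$. Doing this for an orthonormal basis of $\Omega$ proves the claim.

\emph{Step 3: the linear system.}
Let $\mathbb J:=\C[\xi_1,\dots,\xi_N]/(\xi)^{k+1}$. Expressions such as $f(\zeta+\xi)$ denote Taylor expansions with values in $\mathbb J$. Put
\[
U(\zeta,\xi):=\sum_{|\alpha|\le k}\frac{\xi^\alpha}{\alpha!}\,T_{\partial^\alpha f}(\zeta-\xi).
\]
This is a holomorphic function of $\zeta$ with values in $\operatorname{End}\Omega\otimes\mathbb J$, bounded by $C\epsilon$ on $\frac14\BB$. By (\ref{eq_eig}), the pair $(f,U)$ solves
\begin{equation}\label{eq_sys}
f(y+\xi)\,\eta(y)=\big(U(y+\xi,\xi)\eta\big)(y)\quad\text{for all }y\in Z^\circ,\ \eta\in\Omega,
\end{equation}
on its domain. The polynomial solutions of (\ref{eq_sys}) form a submodule
\[
M\subset\C[\zeta]\otimes\big(\C\oplus(\operatorname{End}\Omega\otimes\mathbb J)\big).
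\]
Within one affine chart, a change of $(x,t)$ transforms $M$ by an affine substitution and by a dilation of $\xi$. The latter is a linear automorphism of the space of coefficients. So $M$ is generated in bounded degree.

Let us check that holomorphic solutions are sections of $M\OO$. Clearing denominators, write $\eta=Q_\eta\eta_0$, where $\eta_0$ is a fixed rational form, non-zero on each component, and $Q_\eta\in\C[Z]$. Then (\ref{eq_sys}) says that certain $\mathbb J$-valued functions vanish on $Z$. Let $M_l$ be the module of polynomial solutions modulo $(\xi)^l$, and assume by induction that the holomorphic solutions modulo $(\xi)^l$ are the sections of $M_l\OO$. Multiplying a pair by a function $a$ multiplies both sides of (\ref{eq_sys}) by $a(y+\xi)$. Hence the part of degree $l$ of the difference of the two sides defines a $\C[\zeta]$-linear map $M_l\to\C[Z]^s$ with kernel $M_{l+1}$. On holomorphic solutions, it defines the analytification of this map. Analytification is exact and preserves reducedness \cite{GAGA}, so the analytic kernel is $M_{l+1}\OO$. This completes the induction.

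\emph{Step 4: conclusion.}
Apply Proposition \ref{prop_div} on $\frac14\BB$, with the norm $|f|+\epsilon^{-1}\|U\|$ on the space of coefficients. On a smaller fixed ball we get $(f,U)=\sum a_i(P_i,U_i)$, with $|a_i|\le C$ and $(P_i,U_i)\in M$. For a fixed $D_0$ we have
\[
|P_i|\le(1+|\zeta|)^{D_0},\qquad\|U_i\|\le\epsilon(1+|\zeta|)^{D_0}\quad\text{on }\C^N .
\]
The derivatives of $U_i$ satisfy the same bound up to a constant. Let $y\in Z^\circ$ and $|\alpha|\le k$. By (\ref{eq_sys}), the non-zero functional $\eta\mapsto\eta(y)$ is an eigenvector of the transpose of the coefficient of $\xi^\alpha$ in $U_i(y+\xi,\xi)$. Its eigenvalue is $\partial^\alpha P_i(y)/\alpha!$. An eigenvalue is bounded by the norm of the operator, so
\begin{equation}\label{eq_small}
|\partial_\zeta^\alpha P_i|\le C\epsilon(1+|\zeta|)^{D_0}\quad\text{on all of }Z,\qquad|\alpha|\le k .
\end{equation}

Put $v_i:=Z_0^DP_i$ with $D\ge D_0+2k+1$. These sections vanish to order $>k$ on the hyperplane at infinity. The coordinate vector fields of the other standard charts have quadratic coefficients in $z$. So on the affine part of $X$,
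\[
[v_i]_t\le C(1+|z|)^{2k-D}\max_{|\alpha|\le k}|\partial_\zeta^\alpha P_i| .
\]
Together with (\ref{eq_chord}) and (\ref{eq_small}), this gives (\ref{eq_two}) after a constant is moved into $a_i$.
\end{proof}

\section{From local to global estimates}\label{sect_glob}

This section globalizes the division theorems. We recall some standard estimates in Section \ref{sect_std}, prove a lifting theorem in Section \ref{sect_lift}, and apply it to extensions in Section \ref{sect_atom}. Throughout, $p$ is large, $t=p^{-1/2}$, and $\Gamma\subset X$ is a maximal $t$-separated subset. We write $k_c(x,x'):=e^{-cd(x,x')/t}$.

\subsection{Standard estimates}\label{sect_std}

In a chart, multiply a fixed holomorphic frame of $L$ by the exponential of a quadratic polynomial. This gives frames $e_x$ with
\begin{equation}\label{eq_frame}
-\log|e_x|^2(x+z)=\pi H_x(z)+O(|z|^3),
\end{equation}
where $H_x$ is the Hermitian form of $\omega$ at $x$. On $B(x,rt)$, the norm $|e_x^p|$ is comparable to $1$ and $|he_x^p|_p$ is comparable to $[h]_t$, with constants depending only on $r$.

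The mean value inequality for plurisubharmonic functions holds on analytic sets, by the Lelong--Jensen formula \cite[Ch.~III]{Dem}. Applied to $h$ and its derivatives, it gives, for holomorphic sections $f$ of $L^p$, $x\in X$ and $y\in Y$,
\begin{equation}\label{eq_mean}
|f(x)|\le C\int_{B(x,t)}|f|\,dv_{X,p},\qquad|f|_p(y)\le C\int_{Y\cap B(y,t)}|f|_p\,dv_{Y,p}.
\end{equation}
The ball $B(x,rt)$ has mass at most $C(1+r)^{2n}$ for $dv_{X,p}$, for $dv_{Y,p}$ (by Lelong's monotonicity), and for the counting measure of $\Gamma$. By Schur's test, the kernels $k_c$ define uniformly bounded operators between the $L^q$-spaces of these three measures. Compositions of such kernels, and their products with powers of $\varrho_x(x')$, are dominated by kernels $Ck_c$ with a smaller $c$. We use these facts without comment.

For a fixed $b$, let $B_p$ be the Bergman projector of $L^p\otimes A^{-b}$. By Ma--Marinescu \cite{MM}, its kernel with respect to $dv_{X,p}$ satisfies
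\begin{equation}\label{eq_berg}
t^l|\nabla^lB_p(x,x')|\le C_l\,k_c(x,x').
\end{equation}
By Dai--Liu--Ma \cite{DLM}, in the frames (\ref{eq_frame}) and at the scale $t$, it converges locally uniformly to the Bargmann kernel, uniformly in the base point. In particular, $|B_p(x,x')|\ge c_r>0$ when $d(x,x')\le rt$ and $p$ is large.

Finally, let $\mathcal D:=\dbar+\dbar^*$ act on forms with values in $L^p\otimes A^{-b}$. By the Bochner--Kodaira formula, $\|\mathcal Du\|\ge c\sqrt p\,\|u\|$ for forms of type $(0,i)$ with $i\ge1$. On these forms put $G:=\dbar^*\mathcal D^{-2}$. Then $\dbar G\alpha=\alpha$ whenever $\dbar\alpha=0$. For a real Lipschitz function $\psi$,
\[
\operatorname{Re}\langle\mathcal D^2u,e^{2\psi}u\rangle=\|\mathcal D(e^\psi u)\|^2-\|[\mathcal D,\psi]e^\psi u\|^2 .
\]
If $|d\psi|$ is at most a small multiple of $\sqrt p$, this gives $\|e^\psi G\alpha\|\le Ct\|e^\psi\alpha\|$. Taking for $\psi$ a multiple of a distance function, we get
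\begin{equation}\label{eq_agmon}
\big\|1_{B(a,2t)}\,G\,1_{B(a',2t)}\big\|_{L^2\to L^2}\le Ct\,k_c(a,a').
\end{equation}

\subsection{Lifting sections of a quotient sheaf}\label{sect_lift}

A family of norms $\|\cdot\|_x$, $x\in X$, on a finite-dimensional space $V$ is called \emph{$M$-tempered} if $\|v\|_x\le\varrho_x(x')^M\|v\|_{x'}$ for all $v,x,x'$. We use the same symbols for the induced norms on $V\otimes(L^p\otimes A^{-b})_{x'}$.

\begin{thm}\label{thm_lift}
Let $\Sh\subset E:=V\otimes A^{-b}$ be a coherent subsheaf, and let $M\ge0$. There are $R_0,C,c,p_0$ such that the following holds for $p\ge p_0$ and every $M$-tempered family of norms on $V$. Suppose that $g\in H^0(X,L^p\otimes E/\Sh)$ has, for each $a\in\Gamma$, a holomorphic lift $u_a$ over $B(a,R_0t)$ with $\|u_a\|_a\le\beta_a$ pointwise. Then $g$ has a lift $u\in H^0(X,L^p\otimes E)$ with
\[
\|u(x)\|_x\le C\sum_{a\in\Gamma}k_c(x,a)\beta_a .
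\]
\end{thm}

\begin{proof}
Start from $V_0=V$, $b_0=b$, $E_0=E$, $\Sh_0=\Sh$. Given $\Sh_i\subset E_i=V_i\otimes A^{-b_i}$, choose $D_i$ as in Corollary \ref{cor_div}, and put
\[
b_{i+1}:=b_i+D_i,\qquad V_{i+1}:=H^0(X,\Sh_i\otimes A^{b_{i+1}}),\qquad E_{i+1}:=V_{i+1}\otimes A^{-b_{i+1}}.
\]
Let $\Sh_{i+1}$ be the kernel of the evaluation map $\ev:E_{i+1}\to\Sh_i$. These objects do not depend on $p$. We endow $V_{i+1}$ with the norms
\[
\|v\|_x:=\sup_{x'\in X}\|v(x')\|_x\,\varrho_x(x')^{-D_i}.
\]
They are $(M+D_0+\dots+D_i)$-tempered, and $\ev$ does not increase $\|\cdot\|_x$ at the point $x$. By Corollary \ref{cor_div} and (\ref{eq_frame}), there is $\theta>0$ with the following property. For $i<n$ and $r\ge1$, a section of $L^p\otimes\Sh_i$ over $B(a,rt)$ lifts to a section of $L^p\otimes E_{i+1}$ over $B(a,\theta rt)$, with the supremum of $\|\cdot\|_a$ multiplied by at most $C_r$.

Put $r_0:=R_0$ and $r_{i+1}:=\theta(r_i-4)$, with $R_0$ so large that $r_n\ge2$. Consider the tuples $(a_0,\dots,a_i)$ of points of $\Gamma$ for which the balls $B(a_l,2t)$ have a common point. By induction on $i\le n$, we find holomorphic sections $u_{a_0\dots a_i}$ of $L^p\otimes E_i$ over $B(a_0,r_it)$ with
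\[
\ev u_{a_0\dots a_i}=\sum_{l=0}^i(-1)^lu_{a_0\dots\widehat{a_l}\dots a_i}\quad(i\ge1),\qquad\|u_{a_0\dots a_i}\|_{a_0}\le C\sum_l\beta_{a_l}.
\]
Indeed, the alternating sum is a section of $L^p\otimes\Sh_{i-1}$. For $i=1$ this is the hypothesis. For $i>1$ it holds because the \v Cech differential has square zero.

Let $\chi_a$ be a smooth partition of unity with $\chi_a$ supported in $B(a,2t)$ and $|d\chi_a|\le C/t$. Define $(0,i)$-forms with values in $L^p\otimes E_i$ by
\[
\alpha_i:=\sum\chi_{a_0}\,\dbar\chi_{a_1}\wedge\dots\wedge\dbar\chi_{a_i}\cdot u_{a_0\dots a_i}.
\]
Since $\sum\chi_a=1$ and $\sum\dbar\chi_a=0$, we have $\dbar\alpha_i=\ev\alpha_{i+1}$ for $i<n$. Let $G$ act on $V_i$-valued forms componentwise. Put
\[
\mu_{n+1}:=0,\qquad\mu_i:=G(\alpha_i-\ev\mu_{i+1})\quad(i=n,\dots,1),\qquad u:=\alpha_0-\ev\mu_1 .
\]
As $\ev\circ\ev=0$, descending induction shows that each form $\alpha_i-\ev\mu_{i+1}$ is $\dbar$-closed. In particular, $u$ is holomorphic. Locally, $u-u_a$ is the image under $\ev$ of a smooth section of $L^p\otimes E_1$. Taking holomorphic Taylor series and using Krull's intersection theorem, we see that $u-u_a$ is a section of $L^p\otimes\Sh$. So $u$ lifts $g$.

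It remains to estimate $u$. Let $N_a(\alpha)$ be the $L^2$-norm of $\|\alpha\|_a$ over $B(a,2t)$. Write $\alpha=\sum\chi_{a'}\alpha$, and expand each term in an Auerbach basis for $\|\cdot\|_{a'}$. Then (\ref{eq_agmon}) and temperedness give
\[
N_a(G\alpha)\le Ct\sum_{a'}k_c(a,a')N_{a'}(\alpha).
\]
We also have $N_a(\alpha_i)\le Ct^{-i}\sum_{d(a,a')<4t}\beta_{a'}$. Hence $N_a(\mu_i)\le Ct^{1-i}\sum_{a'} k_c(a,a')\beta_{a'}$. The case $i=1$ bounds $N_a(u)$, and the mean value inequality finishes the proof.
\end{proof}

\subsection{Atomic decompositions and the local extension constant}\label{sect_atom}

We now fix $D$ so large that Theorem \ref{thm_two} holds, as well as Corollary \ref{cor_div} for $\II\subset\OO_X$. From here on,
\[
V:=H^0(X,A^D),\qquad W:=H^0(X,A^D\otimes\II)\subset V,
\]
and $B_p$ is the Bergman projector of $L^p\otimes A^{-D}$. For $v\in V$ and $\epsilon>0$, put
\begin{equation}\label{eq_norms}
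\|v\|_x:=\sup_X|v|\varrho_x^{-D},\quad\|v\|_{x,Y}:=\sup_Y\,[v]_t\,\varrho_x^{-D},\quad\|v\|_{x,\epsilon}:=\max\big(\|v\|_x,\epsilon^{-1}\|v\|_{x,Y}\big).
\end{equation}
The first and third families are $D$-tempered norms. All three make sense for any real $t\in(0,1]$.

For an $L^2$-section $U$ of $V\otimes L^p\otimes A^{-D}$, let $SU:=\ev(B_pU)\in H^0(X,L^p)$. Thus
\[
SU=\int_Xh_x\,dv_{X,p}(x),\qquad h_x:=\ev\big(B_p(\cdot,x)U(x)\big).
\]
By (\ref{eq_berg}), the ``atoms'' $h_x$ satisfy
\begin{equation}\label{eq_atom}
|h_x|\le Ck_c(\cdot,x)\|U(x)\|_x\ \text{ on }X,\qquad|h_x|_p\le Ck_c(\cdot,x)\|U(x)\|_{x,Y}\ \text{ on }Y .
\end{equation}
If $U$ takes values in $W$, then $SU\in H^0(X,L^p\otimes\II)$.

\begin{prop}\label{prop_atom}
The following holds with constants independent of $p$ and $\epsilon$.

a) Every $f\in H^0(X,L^p)$ equals $SU$ for some $U$ with
\[
\|U(x)\|_{x,\epsilon}\le C\int_Xk_c(x,\cdot)|f|\,dv_{X,p}+\frac C\epsilon\int_Yk_c(x,\cdot)|f|_p\,dv_{Y,p}.
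\]

b) Every $f\in H^0(X,L^p\otimes\II)$ equals $SU$ for some $W$-valued $U$ with
\[
\|U(x)\|_x\le C\int_Xk_c(x,\cdot)|f|\,dv_{X,p}.
\]
\end{prop}

\begin{proof}
For a), apply Theorem \ref{thm_lift} to the kernel of $\ev:V\otimes A^{-D}\to\OO_X$, with the norms $\|\cdot\|_{x,\epsilon}$. Theorem \ref{thm_two}, used at the scale $s=R_0t/\theta$ in the frame $e_a^p$, gives local lifts with
\[
\beta_a=C\sup_{B(a,s)}|f|+C\epsilon^{-1}\sup_{Y\cap B(a,s)}|f|_p .
\]
We bound these suprema by (\ref{eq_mean}). The global lift $U$ is holomorphic, so $SU=\ev U=f$. For b), use $\ev:W\otimes A^{-D}\to\II$ and Corollary \ref{cor_div} in the same way.
\end{proof}

Let $\Pi_p$ be the orthogonal projector from $L^2(X,L^p)$ onto $H^0(X,L^p\otimes\II)$. If $f$ is any holomorphic extension of $g$, then $\E_pg=f-\Pi_pf$. The proof of the next statement adapts the weighted argument of Delin \cite{Del}.

\begin{prop}\label{prop_proj}
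The kernel of $\Pi_p$ satisfies $|\Pi_p(x,x')|\le Ck_c(x,x')$.
\end{prop}

\begin{proof}
Let $\psi:=\delta\,d(\cdot,x')/t$ with $\delta$ small, and let $u=\Pi_ph$. Write $u=SU$ as in Proposition \ref{prop_atom}.b). Then the $L^2$-norm of $e^{\psi(x)}\|U(x)\|_x$ is at most $C\|e^\psi u\|$. The section $u':=S(e^{2\psi}U)$ lies in the image of $\Pi_p$. We have
\[
e^{-\psi(x_1)-\psi(x_2)}\big|e^{2\psi(x_1)}-e^{2\psi(x_2)}\big|\le2\delta\,\frac{d(x_1,x_2)}{t}\,e^{\delta d(x_1,x_2)/t}.
\]
So (\ref{eq_atom}) gives $\|e^{-\psi}(u'-e^{2\psi}u)\|\le C\delta\|e^\psi u\|$. Choose $\delta$ with $C\delta\le\frac12$. Then
\[
\|e^\psi u\|^2=\langle h,u'\rangle+\langle u,e^{2\psi}u-u'\rangle\le\tfrac32\|e^\psi h\|\,\|e^\psi u\|+\tfrac12\|e^\psi u\|^2 .
\]
Take for $h$ the Bergman kernel of $L^p$ at $x'$. Then $u=\Pi_p(\cdot,x')$, and $\|e^\psi h\|\le C$ by (\ref{eq_berg}). We conclude by (\ref{eq_mean}).
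\end{proof}

We can now compare the local and global extension problems. Let $R_0$ be the constant of Theorem \ref{thm_lift} for $\II\subset\OO_X$. Note that $\lambda_R\ge1$, as the function $f=1$ shows.

\begin{prop}\label{prop_comp}
a) For every $R\ge1$ there are $C,c$ such that for large $p$ and all jets $g$,
\[
|\E_pg(x)|\le C\lambda_R(R_0t)\int_Yk_c(x,\cdot)|g|_p\,dv_{Y,p}.
\]
Consequently, $\Lambda_{p,q}\le\|\E_p\|_{L^q\to L^q}\le C\lambda_R(R_0t)$ for all $q\in[1,\infty]$.

b) There are $R_1,C$ such that $\lambda_{R_1}(s)\le C\Lambda_{p,q}$ for large $p$, all $s\in[t/2,R_0t]$ and all $q\in[1,\infty]$.
\end{prop}

\begin{proof}
a) By (\ref{eq_lambda}), (\ref{eq_frame}) and (\ref{eq_mean}), the jet $g$ has a lift over $B(a,R_0t)$ bounded by
\[
C\lambda_R(R_0t)\int_{Y\cap B(a,(RR_0+1)t)}|g|_p\,dv_{Y,p}.
\]
Theorem \ref{thm_lift} gives an extension $f$ which satisfies the required bound. By Proposition \ref{prop_proj}, so does $f-\Pi_pf$.

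b) Let $R_1:=2/\theta$, with $\theta$ from Theorem \ref{thm_two}. Let $f$ be holomorphic on $B(x,R_1s)$, with $[f]_s\le1$ on $Y$. It is bounded by some number $K$ on the ball of half the radius. Apply Theorem \ref{thm_two} on that ball to $f/K$, with $\epsilon=C/K$, and multiply the resulting $v_i$ by $K$. We get
\[
f=\sum a_iv_i\ \text{ on }B(x,s),\qquad|a_i|\le C,\quad\|v_i\|_{x,Y}\le C,
\]
with constants independent of $K$. Let $\sigma:=B_p(\cdot,x)$, viewed as a section by means of a unit vector over $x$. Then $\|v_i\sigma\|_{L^q(Y)}\le C$. So the jet of $v_i\sigma$ has an extension $f_i$ with $\|f_i\|_{L^q(X)}\le C\Lambda_{p,q}$, and $\sup|f_i|\le C\Lambda_{p,q}$ by (\ref{eq_mean}). Since $|\sigma|\ge c$ on $B(x,s)$, we can take $f':=\sum a_if_i/\sigma$.
\end{proof}

\section{Asymptotics of the extension operator}\label{sect_as}

Here we prove Theorems \ref{thm_main}, \ref{thm_lq} and \ref{thm_local}. Section \ref{sect_resc} studies rescaled limits, and Section \ref{sect_loc} shows that almost extremal jets can be chosen concentrated at one point. In Section \ref{sect_omin} we use o-minimality to transport these jets from a subsequence to all values of $p$.

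\subsection{Rescaled limits}\label{sect_resc}

Let $x_j\to x_\infty$ and $t_j\to0$. Fix a chart around $x_\infty$ in which $\omega(x_\infty)$ is the standard form, and a holomorphic frame of $A$ of norm $1$ at $x_\infty$. For a section $v$ of a power of $A$, put $v^{x,t}(\zeta):=v(x+t\zeta)$. When $t=p^{-1/2}$, we use the same notation for sections of $L^p$ and of $L^p\otimes A^{-D}$, written in the frame $e_x^p$. If $v_j\in V$ and $\|v_j\|_{x_j}\le1$ at the scale $t_j$, then $|v_j^{x_j,t_j}|\le C(1+|\zeta|)^D$. So a subsequence converges locally uniformly to a polynomial.

Let $\mathscr F$ be the space of entire functions in $L^2(\C^n,e^{-\pi|\zeta|^2})$, and let $\mathscr P$ be the orthogonal projector onto it. Let $\mathscr F_0$ be the set of all $\mathscr Pu$ with $u\in L^2$ compactly supported. Suppose that $t_j=p_j^{-1/2}$. We say that holomorphic sections $f_j$ of $L^{p_j}$, or of $L^{p_j}\otimes A^{-D}$, \emph{converge} to $f\in\mathscr F$ if
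\[
|f_j|\le Ck_c(\cdot,x_j)\ \text{ for some }C,c>0,\qquad f_j^{x_j,t_j}\to f\ \text{ locally uniformly}.
\]
Scalar products of convergent sequences converge. The properties of the Bergman kernel recalled in Section \ref{sect_std} give the following fact.

\smallskip\noindent
$(*)$ \emph{If the $u_j$ are supported in $B(x_j,rt_j)$ and $u_j^{x_j,t_j}\to u$ weakly in $L^2$, then $B_{p_j}u_j$ converges to $\mathscr Pu$.}

\begin{lem}\label{lem_limit}
Let $(w_{l,j})_l$ be an Auerbach basis of $(W,\|\cdot\|_{x_j})$ at the scale $t_j$, and suppose that $w_{l,j}^{x_j,t_j}\to w_l^\infty$.

a) The ideals $\II_j$ converge to the ideal generated by the polynomials $w_l^\infty$.

b) Let $t_j=p_j^{-1/2}$, and let $\mathscr N\subset\mathscr F$ be the closure of $\sum_lw_l^\infty\mathscr F_0$. If sections $f_j$ of $L^{p_j}$ converge to $f$, then $\|f_j-\Pi_{p_j}f_j\|_{L^2(X)}\to\dist(f,\mathscr N)$.
\end{lem}

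\begin{proof}
a) Condition (i) is clear. For (ii), let sections $h_j$ of $\II_j$ converge uniformly near $\zeta_0$. Apply Corollary \ref{cor_div} at the point $x_j+t_j\zeta_0$, at a scale comparable to $t_j$, and expand the resulting elements of $W$ in the basis. On a fixed ball around $\zeta_0$ this gives $h_j=\sum a_{l,j}w_{l,j}^{x_j,t_j}$, with bounded holomorphic coefficients. We conclude by Montel's theorem.

b) By Proposition \ref{prop_proj}, every subsequence of $\Pi_{p_j}f_j$ has a further subsequence converging to some $h\in\mathscr F$. It suffices to show that $h$ is the projection of $f$ to $\mathscr N$. By $(*)$, every element of $\sum w_l^\infty\mathscr F_0$ is a limit of sections of $L^{p_j}\otimes\II$. Hence $f-h\perp\mathscr N$.

By Proposition \ref{prop_atom}.b) and temperedness, $\Pi_{p_j}f_j=\sum_lw_{l,j}B_{p_j}u_{l,j}$ with $|u_{l,j}|\le Ck_c(\cdot,x_j)$. Truncating the $u_{l,j}$ to $B(x_j,rt_j)$ changes this sum by $O(e^{-cr})$ in $L^2$. By $(*)$, the truncated sums converge along a subsequence to an element of $\mathscr N$. Letting $r\to\infty$, we get $h\in\mathscr N$.
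\end{proof}

\subsection{Localization of extremal jets}\label{sect_loc}

\begin{lem}\label{lem_loc}
For every $\delta\in(0,1)$ there are $r,C_\delta$ such that the following holds for large $p$, with $\epsilon:=\|\E_p\|^{-1}$. There are a point $x\in X$ and a section $f=\sum_{i=1}^{\dim V}v_i\,B_pu_i$ such that
\[
\|f-\Pi_pf\|_{L^2(X)}=1,\qquad\|f\|_{L^2(Y)}^2\le(1+\delta)\epsilon^2 .
\]
Here $v_i\in V$, $\|v_i\|_x\le1$, $\|v_i\|_{x,Y}\le\epsilon$, and the $u_i$ are supported in $B(x,rt)$, with $\|u_i\|_{L^2}\le C_\delta$.
\end{lem}

\begin{proof}
We use the IMS localization formula from spectral theory. Put
\[
\|U\|^2:=\int_X\|U(x)\|_{x,\epsilon}^2\,dv_{X,p}(x),\qquad Q(U):=\epsilon^{-2}\|SU\|_{L^2(Y)}^2-(1+\delta)\|(1-\Pi_p)SU\|_{L^2(X)}^2 .
\]
Choose a holomorphic $f_0$ with $\Pi_pf_0=0$, $\|f_0\|_{L^2(X)}=1$ and $\|f_0\|_{L^2(Y)}=\epsilon$. By Proposition \ref{prop_atom}.a), $f_0=SU_0$ with $\|U_0\|^2\le C_0$, where $C_0$ is independent of $p$. We have $Q(U_0)=-\delta$.

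By (\ref{eq_atom}) and Proposition \ref{prop_proj}, the Hermitian form $Q(U)$ is a double integral over $X\times X$ whose integrand is bounded by
\[
Ck_c(x,x')\,\|U(x)\|_{x,\epsilon}\,\|U(x')\|_{x',\epsilon}.
\]
Choose real functions $\varphi_a$ with $\sum\varphi_a^2=1$, supported in balls of radius $rt$, with bounded overlap and with Lipschitz constants at most $C/(rt)$. Then
\[
1-\sum_a\varphi_a(x)\varphi_a(x')=\frac12\sum_a\big(\varphi_a(x)-\varphi_a(x')\big)^2\le C\,\frac{d(x,x')^2}{r^2t^2}.
\]
Hence $|\sum_aQ(\varphi_aU_0)-Q(U_0)|\le Cr^{-2}$. For large $r$, therefore,
\[
\sum_aQ(\varphi_aU_0)\le-\frac\delta2\le-\frac{\delta}{2C_0}\sum_a\|\varphi_aU_0\|^2 .
\]
So some non-zero $U=\varphi_aU_0$ satisfies $Q(U)\le-\frac{\delta}{2C_0}\|U\|^2$. Normalize it so that $\|(1-\Pi_p)SU\|_{L^2(X)}=1$. Then $f:=SU$ satisfies the two displayed conditions, and $\|U\|^2\le4C_0/\delta$. Let $x$ be the center of the ball which supports $U$. We expand $U=\sum v_iu_i$ in an Auerbach basis for $\|\cdot\|_{x,\epsilon}$. The bound on $u_i$ follows from temperedness.
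\end{proof}

\subsection{The exponent and the constant}\label{sect_omin}

We use the following facts. The globally subanalytic sets form an o-minimal structure $\R_{\rm an}$, which is contained in the o-minimal structure $\R_{\rm an,exp}$; see \cite{vdDM}. In both structures, a definable subset of $(0,1)$ which accumulates at $0$ contains an interval $(0,t_0)$, and a definable function on $(0,t_0)$ is monotone near $0$. A globally subanalytic function on $(0,t_0)$ either vanishes near $0$ or is asymptotic to $ct^\sigma$, with $c\ne0$ and $\sigma\in\mathbb Q$.

By Comte--Lion--Rolin \cite{CLR}, the finite volumes of the members of a globally subanalytic family are polynomials in globally subanalytic functions of the parameter and their logarithms. So they are definable in $\R_{\rm an,exp}$. The same holds for integrals of non-negative globally subanalytic functions over such a family, since these are the volumes of the regions under the graphs.

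\begin{proof}[Proof of Theorem \ref{thm_main}]
\emph{Step 1: transplantation.}
Let $p_j\to\infty$ be any sequence, and let $\delta\in(0,1)$. Lemma \ref{lem_loc} gives points $x_j$ and sections $f_j=\sum_iv_{i,j}B_{p_j}u_{i,j}$. Choose Auerbach bases $w_{l,j}$ of $(W,\|\cdot\|_{x_j})$. After passing to a subsequence, $x_j\to x_\infty$, the rescalings of $v_{i,j}$ and $w_{l,j}$ converge to polynomials $v_i^\infty$ and $w_l^\infty$, and the rescalings of $u_{i,j}$ converge weakly to compactly supported functions $u_i$. By $(*)$ and Lemma \ref{lem_limit}.b), the sections $f_j$ converge to
\[
f_\infty:=\sum_iv_i^\infty\,\mathscr Pu_i,\qquad\text{and}\qquad\dist(f_\infty,\mathscr N)=1 .
\]

A \emph{configuration} is a tuple $\cf=(t,x,(v_i),(w_l))$ in which $t>0$ is small, $x$ is close to $x_\infty$, $v_i\in V$ satisfy $\|v_i\|_x\le1$, and $(w_l)$ is an Auerbach basis of $(W,\|\cdot\|_x)$. All norms are taken at the scale $t$. Put
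\[
\Theta(\cf):=t+|x-x_\infty|+\sum_i\sup_\BB|v_i^{x,t}-v_i^\infty|+\sum_l\sup_\BB|w_l^{x,t}-w_l^\infty|,\qquad\epsilon(\cf):=\max_i\|v_i\|_{x,Y}.
\]
The expressions (\ref{eq_norms}) are semialgebraic in $(t,x,v)$, and the chart is analytic. So the set of configurations and the functions $\Theta$ and $\epsilon$ are globally subanalytic. The data above form configurations $\cf_j$ with
\begin{equation}\label{eq_cj}
\Theta(\cf_j)\to0,\qquad\epsilon(\cf_j)\le\|\E_{p_j}\|^{-1}.
\end{equation}

For any configuration with $t=p^{-1/2}$, let $\tilde u_i$ be the section of $L^p\otimes A^{-D}$ with $\tilde u_i^{x,t}=u_i$, and put $f_\cf:=\sum_iv_iB_p\tilde u_i$. Along any sequence with $\Theta(\cf)\to0$, the rescalings of $v_i$ and $w_l$ converge locally uniformly on $\C^n$, by Vitali's theorem. So $f_\cf$ converges to $f_\infty$. From Lemma \ref{lem_limit}.b) and (\ref{eq_berg}), we get
\begin{equation}\label{eq_transp}
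\|f_\cf-\Pi_pf_\cf\|_{L^2(X)}\to1\ \text{ as }\Theta(\cf)\to0,\qquad\|f_\cf\|_{L^2(Y)}\le C\epsilon(\cf).
\end{equation}

\emph{Step 2: the exponent.}
Take $\delta=\frac12$. Choose $\Theta_0>0$ such that the first norm in (\ref{eq_transp}) is at least $\frac12$ whenever $\Theta(\cf)\le\Theta_0$. Let $e(t)$ be the infimum of $\epsilon(\cf)$ over all configurations of scale $t$ with $\Theta(\cf)\le\Theta_0$. This function is globally subanalytic. By (\ref{eq_cj}), its domain accumulates at $0$, so it contains an interval $(0,t_0)$. By (\ref{eq_cj}) and (\ref{eq_transp}),
\[
\|\E_p\|\cdot e(p^{-1/2})\ge c\ \text{ for all large }p,\qquad\|\E_{p_j}\|\cdot e(p_j^{-1/2})\le1 .
\]
In particular, $e$ does not vanish near $0$. So $e(t)\sim c't^{2\gamma}$ with $\gamma\in\mathbb Q$. We conclude that $\|\E_p\|\ge cp^\gamma$ for all large $p$, and that $\|\E_p\|\le Cp^\gamma$ along our subsequence. Therefore
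\[
\gamma=\liminf_{p\to\infty}\frac{\log\|\E_p\|}{\log p},
\]
which does not depend on the sequence we started from. Every sequence thus has a subsequence along which $p^{-\gamma}\|\E_p\|$ is bounded. Hence
\begin{equation}\label{eq_order}
cp^\gamma\le\|\E_p\|\le Cp^\gamma\quad\text{for all large }p .
\end{equation}
Proposition \ref{prop_comp}.b) and the inequality $\lambda_{R_1}\ge1$ give $\gamma\ge0$.

\emph{Step 3: the constant.}
Let $c_0:=\limsup p^{-\gamma}\|\E_p\|\in(0,\infty)$. Run Step 1 for a sequence realizing this upper limit and for an arbitrary $\delta$. We consider only configurations with
\begin{equation}\label{eq_adm}
\epsilon(\cf)\le2c_0^{-1}t^{2\gamma}.
\end{equation}
The $\cf_j$ satisfy this for large $j$. Let $|\cdot|_{\rm mod}$ be the pointwise norm (\ref{eq_jet}) on flat $\C^n$, for $p=1$ and the weight $e^{-\pi|\zeta|^2}$. For $r>0$ and small $t$, put
\[
J(\cf):=t^{-4\gamma}\int_{t^{-1}(Y-x)\,\cap\,r\BB}\Big|\sum_iv_i^{x,t}\,\mathscr Pu_i\Big|_{\rm mod}^2,
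\]
where we integrate with respect to the Euclidean volume of each component. The functions $\mathscr Pu_i$ are entire, so the integrand is globally subanalytic in $(\cf,\zeta)$. Hence $J$ is definable in $\R_{\rm an,exp}$.

By (\ref{eq_adm}), the functions $t^{-2\gamma}\partial^\alpha v_i^{x,t}$, $|\alpha|\le k$, are $O((1+|\zeta|)^D)$ on $t^{-1}(Y-x)$. By the Leibniz rule, $t^{-4\gamma}|f_\cf|_p^2$ is a Hermitian form in these functions. As $\Theta(\cf)\to0$, its coefficients converge uniformly on $r\BB$ to those of the integrand of $J$. The ratio of the two volume forms tends to $1$, and the volumes stay bounded. On the rest of $Y$, we have $t^{-4\gamma}|f_\cf|_p^2\le Ck_c(\cdot,x)$. Therefore
\begin{equation}\label{eq_J}
\limsup_{\Theta(\cf)\to0}\Big|t^{-4\gamma}\|f_\cf\|_{L^2(Y)}^2-J(\cf)\Big|\le Ce^{-cr},
\end{equation}
with $C,c$ independent of $r$. The same argument applies to the sections $f_j$ and the configurations $\cf_j$. Fix $r$ so that $Ce^{-cr}\le\delta$. By Lemma \ref{lem_loc}, for large $j$,
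\[
J(\cf_j)\le J_0:=(1+\delta)c_0^{-2}+2\delta .
\]

Now consider the infimum of $\Theta(\cf)$ over all configurations of scale $t$ which satisfy (\ref{eq_adm}) and $J(\cf)\le J_0$. It is a definable function of $t$, and it tends to $0$ along $t_j$. By o-minimality, it is defined for all small $t$ and tends to $0$ with $t$. We can therefore choose such a configuration for every large $p$, with $\Theta\to0$. By (\ref{eq_transp}) and (\ref{eq_J}),
\[
\liminf_{p\to\infty}p^{-2\gamma}\|\E_p\|^2\ge(J_0+\delta)^{-1}.
\]
Letting $\delta\to0$ gives $\liminf p^{-\gamma}\|\E_p\|\ge c_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_lq} and \ref{thm_local}]
Proposition \ref{prop_comp}.b) with $q=2$ and (\ref{eq_order}) give $\lambda_{R_1}(s)=O(s^{-2\gamma})$ as $s\to0$. Proposition \ref{prop_comp}.a) and (\ref{eq_order}) give $\lambda_R(R_0p^{-1/2})\ge c_Rp^\gamma$ for every $R$. This proves Theorem \ref{thm_local}. Inserting these two bounds for $R=R_1$ back into Proposition \ref{prop_comp}, we obtain (\ref{eq_pointwise}) and (\ref{eq_lq}).
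\end{proof}

\section{The exponent and the geometry of the singularities}\label{sect_geom}

We now relate $\gamma$ to the singularities of $Y$. Section \ref{sect_noloss} treats general subvarieties and Section \ref{sect_hyp} treats hypersurfaces. Given $x_j\to x_\infty$ and $t_j\to0$, we write $Y_j:=t_j^{-1}(Y-x_j)$.

By Kurdyka \cite{Kur}, $Y$ is a finite union of compact sets, in each of which any two points are joined by a path of length at most $C$ times their distance. Chaining these pieces gives the following property.

\smallskip\noindent
(K) \emph{Any two points of a connected subset of $Y$ of diameter $\rho$ are joined by a path in $Y$ of length at most $C\rho$.}

\subsection{Extension without loss}\label{sect_noloss}

\begin{proof}[Proof of Theorem \ref{thm_crit}.a), b), d)]
a) Let $\II_j\to\II_\infty$, and let $Y_\infty$ be the zero set of $\II_\infty$. By (i), accumulation points of the $Y_j$ lie in $Y_\infty$. If a ball misses infinitely many $Y_j$, then $1$ is a section of $\II_\infty$ over it, by (ii). So $Y_j\to Y_\infty$ locally in the Hausdorff sense. It follows that the $k$-jets of the germs of $\II_\infty$ vanish on $Y_\infty$.

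Assume that $\gamma_k=0$. Let $f$ be holomorphic near $\zeta_0$, with $k$-jet vanishing on $Y_\infty$. Near $\zeta_0$, the $k$-jet of $f$ tends to $0$ uniformly on $Y_j$. By Theorem \ref{thm_local}, on a smaller fixed ball there are $f_j'\to0$ with $f-f_j'\in\II_j$. Hence $f\in\II_\infty$.

Assume now that $\gamma_k>0$, so that $\Lambda_{p,\infty}\to\infty$. Then there are sections $f_p$ with $\sup_X|f_p|=1$ and $\sup_Y|f_p|_p\to0$, each of minimal sup-norm among the extensions of its jet. By Theorem \ref{thm_lift}, there are points $x_p$ such that every lift of this jet over $B(x_p,R_0t)$ has sup-norm at least $c$. Along a subsequence, $x_p$ converges, $f_p^{x_p,t}$ converges to an entire function $f$, and the ideals converge to $\II_\infty=(w_l^\infty)$ as in Lemma \ref{lem_limit}.a). The $k$-jet of $f$ vanishes on $Y_\infty$. If $f$ were a section of $\II_\infty$, Cartan's Theorem B would give $f=\sum a_lw_l^\infty$ with entire $a_l$. Then the lifts $f_p^{x_p,t}-\sum a_lw_{l,p}^{x_p,t}$ would tend to $0$ locally uniformly, a contradiction.

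b) Let $y\in Y$. Consider the function on $Y\cap B(y,R_1t)$ which equals $1$ on the connected component of $y$ and $0$ elsewhere. It is holomorphic, so it extends to this Stein ball. By Theorem \ref{thm_local}, it has an extension to $B(y,t)$ bounded by $C$. By Cauchy's inequality, this extension does not vanish on $B(y,ct)$. So $Y\cap B(y,ct)$ lies in the component of $y$, and we conclude by (K).

d) We have $\gamma_0=0$. Fix $y\in Y$, take $x_j=y$, and choose $p_j$ with $\Lambda_{p_j,\infty}\to1$ and such that the $\II_j$ converge. Then $Y_\infty$ is the tangent cone $T$ of $Y$ at $y$. Let $u$ be a unit vector in the linear span of $T$, and put $\ell:=\langle\cdot,u\rangle\in\mathscr F_0$. By $(*)$, which holds equally for $L^p$, there are sections converging to $\ell$. Extend their restrictions to $Y$ with minimal sup-norm, and pass to a limit. We get an entire function $h$ with
\[
h=\ell\ \text{ on }T,\qquad\sup_{\C^n}|h|e^{-\pi|\zeta|^2/2}\le\sup_T|\ell|e^{-\pi|\zeta|^2/2}.
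\]
Averaging over the circle action, we may replace $h$ by its linear part. Then $h(u)=1$, so $\sup\{|\langle v,u\rangle|:v\in T,\ |v|=1\}\ge1$. This forces $u\in T$, so $T$ is a linear space.

By a), every linear form which vanishes on $T$ belongs to $\II_\infty$. It is then a limit of differentials at $y$ of germs of $\II$, and hence is itself such a differential. So the embedding dimension of $Y$ at $y$ is at most $\dim T=\dim_yY$, and $Y$ is smooth at $y$.
\end{proof}

\subsection{Hypersurfaces}\label{sect_hyp}

Let $Y$ be a hypersurface. Near $x_\infty$, we use as a chart a linear projection of an affine part of $X$ to $\C^n$. A reduced local equation $\phi$ of $Y$ then divides a squarefree polynomial $\Phi$.

Let $\phi_j$ be $\phi(x_j+t_j\zeta)$ divided by the largest modulus of its Taylor coefficients of order $\le\operatorname{mult}_{x_\infty}\phi$. Along a subsequence, $\phi_j$ converges to a non-zero polynomial $\phi_\infty$, of some degree $e$. By the maximum principle, $\II_j=(\phi_j^{k+1})$ converges to $(\phi_\infty^{k+1})$.

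After a generic linear change of coordinates $\zeta=(\zeta',\zeta_n)$, the top degree parts of $\phi_\infty$ and $\Phi$ do not vanish on the $\zeta_n$-axis. Let $r'>0$, and let $r$ be large in terms of $r'$. For large $j$, the function $\phi_j$ on $\{|\zeta'|<r',\ |\zeta_n|<r\}$ is a Weierstrass polynomial $\prod_{i=1}^e(\zeta_n-\tau_{i,j}(\zeta'))$ times a unit which converges to a non-zero constant.

\begin{lem}\label{lem_sheets}
After passing to a subsequence, there is a non-zero polynomial $\Delta(\zeta')$ with the following property. Over any ball with closure in $\{\Delta\ne0\}$, for large $j$, the $\tau_{i,j}$ are holomorphic functions with disjoint graphs. On the $i$-th graph,
\begin{equation}\label{eq_dphi}
c\prod_{l\ne i}|\tau_{i,j}-\tau_{l,j}|\le|d\phi_j|\le C\prod_{l\ne i}|\tau_{i,j}-\tau_{l,j}|,
\end{equation}
and $\sup|d\phi_j|\le C\inf|d\phi_j|$. The constants do not depend on $j$.
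\end{lem}

\begin{proof}
The discriminants of $\Phi(x_j+t_j\zeta)$ with respect to $\zeta_n$ are non-zero polynomials of bounded degree. After normalization, a subsequence converges to some $\Delta\ne0$. Over a ball slightly larger than the given one, they have no zeros for large $j$. So the $\tau_{i,j}$ are holomorphic, bounded and pairwise distinct there. Their derivatives are bounded on the given ball, which gives (\ref{eq_dphi}).

The difference $\tau_{i,j}-\tau_{l,j}$ is an algebraic function of bounded degree and has no zeros. On every complex line it is therefore either constant or $\nu$-valent, with $\nu$ bounded. A $\nu$-valent function $h$ without zeros on the unit disc satisfies $|h(z)|\le\big(\frac{1+|z|}{1-|z|}\big)^{2\nu}|h(0)|$, and $1/h$ satisfies the same inequality; see \cite[Ch.~5]{Hay}. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_crit}.c)]
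By part a), $\gamma_k=0$ if and only if all the limits $\phi_\infty$ are squarefree. This condition does not involve $k$. By part b), it implies that $Y$ is Lipschitz normally embedded.

Conversely, suppose that some $\phi_\infty$ has a multiple factor. Over the center of a ball as in Lemma \ref{lem_sheets}, two of the points of $Y_j$ are at a distance which tends to $0$. They lie on different graphs, so any path joining them in $Y_j$ has length at least $c$. Hence $Y$ is not Lipschitz normally embedded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hyp}]
Let $k=0$. We first show that (\ref{eq_hyp}) holds with $s=\gamma$. Otherwise, there are $x_j\in Y$ and $t_j\to0$ such that $|d\phi_j|=o(t_j^{2\gamma})$ at all points joined to $0$ by a path in $Y_j$ of length at most some fixed $c$. Choose a small $\rho$, and then $\rho'<\rho$, such that $\phi_\infty\ne0$ on $\{|\zeta'|\le\rho',\ |\zeta_n|=\rho\}$. For large $j$, the connected component of $0$ in $Y_j\cap\{|\zeta'|<\rho',\ |\zeta_n|<\rho\}$ projects onto $\{|\zeta'|<\rho'\}$. By (K), $|d\phi_j|=o(t_j^{2\gamma})$ on this component.

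Fix $\zeta_0'$ with $|\zeta_0'|<\rho'$ and $\Delta(\zeta_0')\ne0$. Let $P_j=(\zeta'_0,\tau_{i,j}(\zeta_0'))$ be a point of the component. By Theorem \ref{thm_local}, on a ball of fixed radius around $P_j$ there is a holomorphic function bounded by $Ct_j^{-2\gamma}$ which equals $1$ on the $i$-th graph and $0$ on the others. Restrict it to the line $\zeta'=\zeta_0'$ and divide by the Blaschke product of these zeros. With (\ref{eq_dphi}), this gives
\[
1\le Ct_j^{-2\gamma}\prod_{l\ne i}|\tau_{i,j}-\tau_{l,j}|(\zeta_0')\le Ct_j^{-2\gamma}|d\phi_j(P_j)|,
\]
a contradiction.

Suppose next that (\ref{eq_hyp}) holds for some $s<\gamma$. By Theorem \ref{thm_local}, there are $x_j$, $t_j\to0$ and holomorphic functions $f_j$ on balls exhausting $\C^n$ with the following properties. They satisfy $|f_j|\le1$ on $Y_j$. On a fixed ball, every extension of $f_j|_{Y_j}$ has sup-norm at least $jt_j^{-2s}$.

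Apply (\ref{eq_hyp}) at a point of the $i$-th graph, at a scale which is a small multiple of $t_j$. The corresponding ball $B_Y$ stays on that graph, and $\phi_\infty\not\equiv0$. So Lemma \ref{lem_sheets} gives
\[
\prod_{l\ne i}|\tau_{i,j}-\tau_{l,j}|\ge ct_j^{2s}\quad\text{on compact subsets of }\{\Delta\ne0\}.
\]
Let $F_j$ be the remainder of $f_j$ under division by the Weierstrass polynomial, on a large domain as above. It is holomorphic and equals $f_j$ on $Y_j$. Where the roots are distinct, it is given by Lagrange's formula
\[
F_j=\sum_if_j(\zeta',\tau_{i,j})\prod_{l\ne i}\frac{\zeta_n-\tau_{l,j}}{\tau_{i,j}-\tau_{l,j}}.
\]
Hence $|F_j|\le Ct_j^{-2s}$ over compact subsets of $\{\Delta\ne0\}$. By the maximum principle, the same bound holds on the fixed ball. This contradicts the choice of $f_j$ and proves the first statement.

Finally, let $n=2$. Away from the singular points, (\ref{eq_hyp}) holds with $s=0$. Near a singular point, $\phi$ is a unit times $\prod_i(w-\tau_i(z))$, and the $\tau_i$ have bounded derivatives. Put $\nu_{il}:=\operatorname{ord}_z(\tau_i-\tau_l)\ge1$. For $y=(z,\tau_i(z))$ and $\rho:=\max(|z|,t)$,
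\[
\sup_{B(y,t)}|\phi|\le Ct\prod_{l\ne i}(t+\rho^{\nu_{il}}),\qquad\sup_{B_Y(y,t)}|d\phi|\ge c\prod_{l\ne i}\rho^{\nu_{il}} .
\]
For the second bound, move along the same root in the direction of increasing $|z|$. The ratio of the two suprema is thus at most $Ct\prod_{l\ne i}t^{1-\nu_{il}}$. When $|z|=Kt$ with a large fixed $K$, the ball $B_Y(y,t)$ stays on one sheet, and both bounds are equalities up to constants. This proves (\ref{eq_curve}).
\end{proof}

\end{document}
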